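\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{A Kolchin Type Theorem for\\ Right-Angled Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{com}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\oa}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and Outline}

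The outer automorphism groups of right-angled Artin groups form a family with $GL_n(\Z)$ at one end and $\Out(F_n)$ at the other. At each end there is a normal form for subgroups in which nothing grows exponentially. In this paper we find one normal form for the whole family.

Let $\Gamma$ be a finite simplicial graph with vertex set $X$, and let $n=|X|\geq1$. The \emph{right-angled Artin group} $A$ of $\Gamma$ is generated by $X$, subject to the relations that adjacent vertices commute. Write $\|g\|$ for the least word length of a conjugate of $g$. An element $\oa\in\Out(A)$ is \emph{polynomially growing} if each sequence $\|\oa^k(g)\|$ is bounded by a polynomial in $k$. It is \emph{subexponential} if $\limsup\|\oa^k(g)\|^{1/k}\leq1$ for each $g$. It is \emph{unipotent} if its action on $H_1(A;\Z)\cong\Z^n$ is unipotent. A subgroup is $UPG$ if its elements are unipotent and polynomially growing, and $USG$ if they are unipotent and subexponential.

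For $A=\Z^n$, Kolchin's theorem \cite{Ko} conjugates every $UPG$ subgroup into the upper triangular matrices. For $A=F_n$, Bestvina, Feighn and Handel \cite{BFH} represent every finitely generated $UPG$ subgroup by upper triangular maps of a single marked graph, with at most $\frac{3n}2-1$ edges if $n>1$. They ask whether every $UPG$ subgroup lies in a finitely generated one.

Tori and graphs are cube complexes, and this suggests a common statement. A \emph{marked cube complex} is a compact connected nonpositively curved cube complex $Y$ together with an identification of $\pi_1(Y)$ with $A$ up to conjugation. A \emph{filtration} is an ordering $h_1,\dots,h_m$ of its hyperplanes. An edge dual to $h_i$ has \emph{height} $i$, and $Y_i$ denotes the graph formed by all the vertices and the edges of height at most $i$. A homotopy equivalence $f:Y\to Y$ is \emph{upper triangular} if it fixes the vertices and satisfies
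$$f(e)=v_e\,e\,u_e,\qquad v_e,u_e\text{ loops in }Y_{i-1},$$
for every $i$ and every edge $e$ of height $i$. A subgroup of $\Out(A)$ is \emph{triangular} if all its elements have upper triangular representatives on one filtered marked cube complex.

\begin{thm}[Kolchin Theorem for right-angled Artin groups]\label{main}
For an arbitrary subgroup $\HH$ of $\Out(A)$ the following are equivalent.
\begin{enumerate}
\item $\HH$ is $USG$.
\item $\HH$ is $UPG$.
\item $\HH$ is triangular.
\end{enumerate}
For $n>1$ the cube complex can be chosen with at most $\frac{3n}2-1$ hyperplanes. It can at the same time be chosen to be a graph if $A$ is free, and the one-vertex $n$-torus if $A$ is abelian.
\end{thm}

Thus the bound of \cite{BFH} holds for every $\Gamma$. We do not assume that $\HH$ is finitely generated, and transvections between commuting generators are allowed.

\begin{com}
For $F_n$ it is also shown in \cite{BFH} that the representatives can be chosen to form a copy of $\HH$, up to homotopy relative to the vertices. In particular $\HH$ lifts to $\Aut(F_n)$. This refinement does not extend. Example \ref{bull} is an abelian $UPG$ subgroup, with $n=5$, that has no lift to $\Aut(A)$.
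\end{com}

The proof answers the question above for every right-angled Artin group.

\begin{cor}\label{maximal}
Every $UPG$ subgroup of $\Out(A)$ lies in a maximal one. The maximal $UPG$ subgroups are finitely generated and fall into finitely many conjugacy classes.
\end{cor}

It also turns a hypothesis on powers of single elements into a bound for all products.

\begin{cor}\label{growth}
If every element of $\HH\leq\Out(A)$ is subexponential, then the kernel $\HH_3$ of $\HH\to GL_n(\Z/3\Z)$ is triangular. For each finite $S\subset\HH_3$ there is $C$ such that
$$\|s_1\cdots s_k(g)\|\leq Ck^{n-1}\|g\|$$
for all $k\geq 1$, all $s_1,\dots,s_k\in S$ and all $g\in A$.
\end{cor}

A Jordan block in $GL_n(\Z)$ shows that the exponent cannot be lowered in general.

The closest earlier work is the following. Handel and Mosher \cite{HM} proved a Kolchin theorem for $\Out(F_n)$ relative to a free factor system. Guirardel and Horbez \cite{GH} classified the finitely generated subgroups of the outer automorphism group of any free product, and all subgroups when the free product is toral relatively hyperbolic. Their theorem already removes finite generation for $F_n$. We use it, so we do not give a new proof in the free case. Fioravanti \cite{Fi} proved that a single outer automorphism of a virtually special group grows either polynomially or exponentially; we do not use this. The method of studying $\Out(A)$ through invariant special subgroups comes from Charney and Vogtmann \cite{CV} and from Day and Wade \cite{DW}, who decompose $\Out(A)$ into pieces that include linear groups and automorphism groups of free products.

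As in \cite{BFH}, we first find an invariant tree. A subgroup of $A$ is \emph{special} if it is generated by a subset of $X$.

\begin{thm}\label{tree}
Every $USG$ subgroup of $\Out(A)$ has a conjugate that fixes the Bass--Serre tree of a one-edge splitting of $A$ whose vertex and edge groups are proper special subgroups.
\end{thm}

Here is the plan. We conjugate $\HH$ so that it preserves as many special subgroups as possible. Suppose that $\Theta\subset\Delta$ generate invariant special subgroups and that there is no invariant set between them. We show that all vertices of $D=\Delta\setminus\Theta$ have the same neighbors in $\Theta$. If $D$ is one vertex, we get an invariant HNN extension. If $D$ together with these neighbors is a proper invariant subset of $\Delta$, we get an invariant amalgam. In every other case $\HH$ acts on a subquotient that is free abelian or a free product, and preserves a new factor of it. A further conjugation turns that factor into a new invariant special subgroup without losing any of the old ones, contrary to our choice. This is Proposition \ref{step}, the central step.

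Section \ref{special} supplies the conjugating elements. Sections \ref{unipotent} and \ref{products} supply the new factor. There the theorem of \cite{GH} applies only to finitely generated groups, and we remove this restriction by combining the Nielsen pairs of \cite{BFH} with a chain condition for fixed subgroups. In Section \ref{mainproof} we assemble the splittings into a cube complex.

\section{Special subgroups}\label{special}

\subsection{Elementary automorphisms}

Write $\lk(x)$ for the set of neighbors of $x\in X$, put $\st(x)=\lk(x)\cup\{x\}$, and let $\iota_g(a)=gag^{-1}$. For $\Delta\subset X$, the special subgroup $A_\Delta$ is the right-angled Artin group of the induced subgraph. Killing the other generators gives a retraction $r_\Delta:A\to A_\Delta$.

We say that $\oa$ \emph{preserves} $\Delta$ if it preserves the conjugacy class of $A_\Delta$. In that case, for any representative $\phi$, the map $r_\Delta\phi|_{A_\Delta}$ is an automorphism whose outer class $\oa|\Delta$ depends only on $\oa$. A subset of $\Delta$ is preserved by $\oa$ if and only if it is preserved by $\oa|\Delta$; apply $r_\Delta$ to the conjugating element.

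A pair $\Lambda\subset\Delta$ is a \emph{product pair} if each vertex of $\Lambda$ is adjacent to each vertex of $\Delta\setminus\Lambda$. An outer automorphism preserving both sets then acts on $A_\Delta/A_\Lambda=A_{\Delta\setminus\Lambda}$. Retractions do not increase length, and unipotence passes to invariant subgroups and quotients of $H_1$. So the groups induced in these ways by a $USG$ group are $USG$.

Write $u\leq x$ if $\lk(u)\subset\st(x)$. This is a preorder. The \emph{elementary automorphisms} are the following, where generators not mentioned are fixed:
\begin{itemize}
\item the inversions $u\mapsto u^{-1}$;
\item the transvections $u\mapsto ux$, where $u\leq x$ and $u\neq x$;
\item the partial conjugations $\pi_{x,C}$, which send $u\mapsto xux^{-1}$ for $u\in C$, where $C$ is a union of components of $\Gamma\setminus\st(x)$.
\end{itemize}
Let $\Out^0(A)$ be the subgroup that they generate. For a collection $\GG$ of subsets of $X$, let $\PP(\GG)$ be the group of elements of $\Out^0(A)$ that preserve each member of $\GG$.

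\begin{thm}\label{generators}
\begin{enumerate}
\item {\rm(Servatius \cite{Se}, Laurence \cite{La})} The group $\Out(A)$ is generated by $\Out^0(A)$ and the automorphisms of $\Gamma$.
\item {\rm(Day--Wade \cite{DW})} For every $\GG$, the group $\PP(\GG)$ is generated by the classes of elementary automorphisms that it contains.
\end{enumerate}
\end{thm}

\begin{lem}\label{criterion}
Inversions preserve every $\Delta$. The transvection $u\mapsto ux$ preserves $\Delta$ if and only if $u\notin\Delta$ or $x\in\Delta$. The partial conjugation $\pi_{x,C}$ preserves $\Delta$ if and only if $x\in\Delta$, or $\Delta\setminus\st(x)$ is contained in $C$, or it is disjoint from $C$.
\end{lem}

\begin{proof}
The conditions are clearly sufficient. For a transvection, necessity is seen in homology. Suppose that $x\notin\Delta$, $u\in\Delta\cap C$ and $u'\in\Delta\setminus(C\cup\st(x))$. The vertices $x,u,u'$ are pairwise nonadjacent. Retracting onto the free group that they generate shows that $\pi_{x,C}(uu')=xux^{-1}u'$ is not conjugate into $A_\Delta$.
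\end{proof}

Let $L_u\subset H_1(A;\mathbb Q)$ be the span of the vertices $x\geq u$.

\begin{lem}\label{outzero}
An outer automorphism that preserves every $L_u$ lies in $\Out^0(A)$. In particular, every unipotent outer automorphism lies in $\Out^0(A)$.
\end{lem}

\begin{proof}
Graph automorphisms normalize $\Out^0(A)$, so any $\oa$ can be written $\oa_0\gamma$ with $\oa_0\in\Out^0(A)$ and $\gamma$ a graph automorphism. Elementary automorphisms preserve each $L_u$, so $\oa(L_u)=L_{\gamma(u)}$. If this equals $L_u$ for all $u$, then $\gamma$ is a product of transpositions of vertices $u,v$ with $u\leq v\leq u$. Each such transposition is a product of transvections and inversions.

In any case a positive power of $\oa$ preserves every $L_u$. A unipotent matrix has the same invariant subspaces as its logarithm, and hence the same as each of its positive powers.
\end{proof}

\subsection{Invariant sets}\label{invariant}

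The facts in this subsection are essentially those of \cite{DW}. We include proofs in the form that we need.

Fix $\HH\leq\Out^0(A)$. Let $\GG$ be the collection of all subsets preserved by $\HH$, and call them \emph{invariant}. Put $\PP=\PP(\GG)$. Since $\HH\leq\PP$, these are also exactly the sets preserved by $\PP$.

Write $u\preceq x$ if $u\leq x$ and every invariant set containing $u$ contains $x$. For $x\in X$, let $\sim_x$ be the equivalence relation on $X\setminus\st(x)$ generated by declaring two vertices equivalent if they are adjacent, or if they lie in a common invariant set that omits $x$. By Lemma \ref{criterion}, the transvection $u\mapsto ux$ lies in $\PP$ exactly when $u\preceq x$, and $\pi_{x,C}$ lies in $\PP$ exactly when $C$ is a union of $\sim_x$-classes. By Theorem \ref{generators}(2), a set $\Xi$ is therefore invariant if and only if
\begin{enumerate}
\item[(I1)] $u\in\Xi$ and $u\preceq x$ imply $x\in\Xi$, and
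\item[(I2)] for each $x\notin\Xi$, all vertices of $\Xi\setminus\st(x)$ are $\sim_x$-equivalent.
\end{enumerate}
If $\Xi$ lies in an invariant set $\Delta$, only vertices $x\in\Delta$ need to be checked. Intersections of invariant sets are invariant. We write $\cl(\Xi)$ for the smallest invariant set containing $\Xi$.

\begin{lem}\label{closure}
\begin{enumerate}
\item $\cl(u)=\{x: u\preceq x\}$.
\item If $u$ and $u'$ are adjacent, then $\cl(u)\cup\cl(u')$ is invariant.
\item If $C$ is a $\sim_x$-class with at least two elements, then $x\notin\cl(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $W=\{x:u\preceq x\}$ lies in $\cl(u)$ and satisfies (I1). Let $y\notin W$. If $y\notin\cl(u)$, then (I2) holds for $y$ because $W\subset\cl(u)$. Otherwise there is $z\in\lk(u)\setminus\st(y)$. Since $W\subset\st(z)$, every vertex of $W\setminus\st(y)$ is $\sim_y$-equivalent to $z$.

(2) We may assume that $u'\notin\cl(u)$. Let $w\in\cl(u)$ and $w'\in\cl(u')$. Then $u'\in\lk(u)\subset\st(w)$ and $w\ne u'$, so $w\in\lk(u')\subset\st(w')$. Thus $w$ and $w'$ are equal or adjacent. This gives (I2) for the union, and (I1) is clear.

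(3) Let $W$ be the union of the invariant sets that meet $C$ and omit $x$. Each $u\in C$ has a neighbor outside $\st(x)$ or lies in an invariant set omitting $x$. Either way $x\notin\cl(u)$. If $z$ is a neighbor of $u$, then $u\in\lk(z)\setminus\st(x)$, so $x\notin\cl(z)$. By (2), $W$ contains $C$ and all neighbors of $C$. Also by (2), any two vertices of $C$ are joined by a chain in $C$ in which consecutive terms lie together in one of the sets forming $W$.

If $y\notin W$, then $\st(y)$ misses $C$, and all these sets omit $y$. Hence all vertices of $W\setminus\st(y)$ are $\sim_y$-equivalent. So $W$ is an invariant set that contains $C$ and omits $x$.
\end{proof}

\begin{prop}\label{extension}
Let $\Delta$ be invariant. An element of $\Out^0(A_\Delta)$ that preserves every invariant subset of $\Delta$ has the form $\oa|\Delta$ with $\oa\in\PP$.
\end{prop}

\begin{proof}
By Theorem \ref{generators}(2) for $A_\Delta$, we may assume that the element is elementary. Inversions extend. If it is the transvection $u\mapsto ux$, then it preserves $\cl(u)$, so $u\preceq x$ by Lemma \ref{closure}(1), and it extends.

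Suppose that it is $\pi_{x,C}$. For $u\in C$ and $u'\in\Delta\setminus(C\cup\st(x))$, Lemma \ref{criterion} gives $x\in\cl\{u,u'\}$. So $u\not\sim_xu'$ by Lemma \ref{closure}(3). If $C'$ is the union of the $\sim_x$-classes that meet $C$, then $\pi_{x,C'}$ is the required extension.
\end{proof}

\section{Unipotent automorphisms}\label{unipotent}

In this section and the next, $B$ is a right-angled Artin group.

\subsection{Periodic elements and free factors}

We use a theorem of Toinet \cite{To}: for every prime $p$, two elements of $B$ that are conjugate in every finite $p$-group quotient are conjugate in $B$. In particular $B$ is residually a finite $p$-group.

\begin{lem}\label{periodic}
Let $\phi\in\Aut(B)$ be unipotent and let $m\geq1$.
\begin{enumerate}
\item If $\phi^m(g)=g$, then $\phi(g)=g$.
\item If $V$ is a free factor of $B$ and $\phi^m(V)$ is conjugate to $V$, then $\phi(V)$ is conjugate to $V$.
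\end{enumerate}
\end{lem}

\begin{proof}
Choose a prime $p$ that does not divide $m$. Let $B_c$ be the quotient of $B$ by the $c$-th term of its lower exponent-$p$ central series. Each $B_c$ is a finite $p$-group on which all endomorphisms of $B$ act, and every finite $p$-group quotient factors through some $B_c$. The action of $\phi$ on $H_1(B;\Z/p\Z)$ has $p$-power order. By Burnside's theorem on the Frattini quotient, so does its action on $B_c$. Hence $\phi$ acts on $B_c$ as a power of $\phi^m$. This proves (1).

For (2), write $B=V*V'$, where both factors may be assumed nontrivial, and let $r:B\to V$ be the retraction. Let $a\in V$. In each $B_c$, the element $\phi(a)$ is conjugate into the image of $V$, and is therefore conjugate to $r\phi(a)$. By Toinet's theorem $\phi(a)$ is conjugate to $r\phi(a)$ in $B$.

So all elements of the finitely generated group $\phi(V)$ are elliptic in the Bass--Serre tree, and this group fixes a vertex. A nontrivial element fixes at most one vertex, so $\phi(V)$ is conjugate into $V$. The same holds for $\phi^{-1}$. Since $V$ is malnormal, $\phi(V)$ is conjugate to $V$.
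\end{proof}

\subsection{A chain condition for fixed subgroups}

For $J\leq\Aut(B)$, let $\Fix(J)$ be the subgroup of elements fixed by all of $J$.

\begin{prop}\label{chain}
If $J_1\leq J_2\leq\cdots$ are groups of unipotent automorphisms of $B$, then the sequence $\Fix(J_i)$ is eventually constant.
\end{prop}

\begin{proof}
The group $B$ has a faithful representation $\rho:B\to GL_d(\mathbb C)$ \cite{DJ}. Precomposition is an action of $\Aut(B)$ by automorphisms of the affine algebraic set $\mathrm{Hom}(B,GL_d(\mathbb C))$. Let $Z_i$ be the Zariski closure of the orbit $\rho J_i$. Choose $i$ with $\dim Z_i$ maximal, and let $j\geq i$ and $g\in\Fix(J_i)$.

Since $Z_i\subset Z_j$ and the dimensions agree, $Z_i$ contains an irreducible component $Z$ of $Z_j$. Evaluation at $g$ is constant on $Z_i$, hence on $Z$. The dense orbit $\rho J_j$ meets $Z$, so $Z$ contains a faithful representation $\rho'$. If $\phi\in J_j$ stabilizes $Z$, then $\rho'(\phi(g))=\rho'(g)$, so $\phi(g)=g$. The stabilizer of $Z$ has finite index in $J_j$. By Lemma \ref{periodic}(1), $g\in\Fix(J_j)$.
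\end{proof}

\section{Free products}\label{products}

A \emph{free factor system} is a set $\FF=\{[G_1],\dots,[G_k]\}$ of conjugacy classes of nontrivial subgroups with $B=G_1*\cdots*G_k*F_\nu$. It is \emph{sporadic} if $k+\nu\leq2$ and $\nu\leq1$. Free factor systems are ordered by inclusion up to conjugacy. By the theorems of Kurosh and Grushko, chains in this order have bounded length.

An \emph{$\FF$-tree} is a nontrivial minimal simplicial $B$-tree with trivial edge stabilizers in which each $G_j$ is elliptic. We suppress vertices of valence two. The nontrivial vertex stabilizers of an $\FF$-tree $T$ form a free factor system $\FF(T)$. We call $T$ a \emph{Grushko tree} if $\FF(T)=\FF$. An \emph{$\FF$-factor} is a vertex stabilizer of an $\FF$-tree. It is \emph{proper} if it is nontrivial and not conjugate to any $G_j$.

We use the following standard facts; see \cite{GL,GH} for background. The intersection of two $\FF$-factors, if nontrivial, is an $\FF$-factor and a free factor of each. Every $\FF$-tree is a collapse of a Grushko tree. Any two Grushko trees are equivariantly quasi-isometric, and their numbers of orbits of edges are bounded. In the sporadic cases $G_1*G_2$ and $G_1*\Z$, the one-edge free splitting with vertex system $\FF$ is fixed by every outer automorphism preserving $\FF$.

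\begin{thm}\label{factor}
Let $\FF$ be nonsporadic, and let $\HH\leq\Out(B)$ be a $USG$ subgroup that preserves each member of $\FF$. Then $\HH$ preserves the conjugacy class of a proper $\FF$-factor.
\end{thm}

\subsection{Finitely generated groups}

An outer automorphism preserving each member of $\FF$ is \emph{fully irreducible} if no nonzero power of it preserves the conjugacy class of a proper $\FF$-factor.

\begin{thm}[{\cite[Theorem 1]{GH}}]\label{GH}
Let $\FF$ be nonsporadic and let $\HH\leq\Out(B)$ preserve each member of $\FF$. Assume that $\HH$ is finitely generated or that $B$ is free. Then $\HH$ contains a fully irreducible element, or a subgroup of finite index preserves the conjugacy class of a proper $\FF$-factor.
\end{thm}

A fully irreducible $\oa$ has a train track representative on a metric Grushko tree $T$, with expansion factor $\lambda>1$ \cite{FM}. An element $g$ with legal axis then has translation lengths $\ell_T(\oa^k(g))=\lambda^k\ell_T(g)>0$. Since $\ell_T$ is at most a constant multiple of $\|\cdot\|$, such an $\oa$ is not subexponential. So Theorem \ref{GH} and Lemma \ref{periodic}(2) prove Theorem \ref{factor} when $\HH$ is finitely generated or $B$ is free.

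For the rest of the section let $\FF$ and $\HH$ be as in Theorem \ref{factor}, with $\FF\neq\emptyset$. Write $\HH$ as the union of finitely generated groups $\HH_1\leq\HH_2\leq\cdots$. We assume that $\HH$ preserves no conjugacy class of proper $\FF$-factors, and derive a contradiction.

\subsection{Fixed Grushko trees}

Let $\Omega$ be the set of all conjugates of $G_1,\dots,G_k$. Each $\omega\in\Omega$ fixes a unique vertex of each $\FF$-tree. By minimality there are such vertices on both sides of every edge. The group $B$ has trivial center, and we identify it with its group of inner automorphisms. If $\HH_i$ fixes an $\FF$-tree, then the action of $B$ on that tree extends to the preimage $\widehat\HH_i$ of $\HH_i$ in $\Aut(B)$.

\begin{lem}\label{refine}
Suppose that $\HH_i$ fixes the $\FF$-trees $T$ and $T'$, and that some vertex stabilizer $V\leq B$ of $T$ is not elliptic in $T'$. Then $\HH_i$ fixes an $\FF$-tree whose vertex system is strictly smaller than $\FF(T)$.
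\end{lem}

\begin{proof}
We first show that the stabilizer $J\leq\widehat\HH_i$ of an oriented edge $e$ of $T$ fixes a point of $T'$. The two sides of $e$ partition $\Omega$ into $J$-invariant sets $\Omega_\pm$. Let $C_\pm\subset T'$ be the convex hull of the vertices fixed by members of $\Omega_\pm$.

Choose Grushko trees $S$ and $S'$ that collapse to $T$ and $T'$. Let $q:S\to T'$ be the composition of a continuous $B$-equivariant quasi-isometry $S\to S'$ with the collapse. There is a constant $c$ such that $q[a,b]$ always lies within distance $c$ of $[q(a),q(b)]$. If $S_\pm$ are the two sides of $e$ in $S$, then $C_\pm\subset q(S_\pm)$. So every point of $C_+\cap C_-$ is within $c$ of $q(e)$. Thus $J$ fixes the center of $C_+\cap C_-$ if this set is nonempty, and fixes the arc joining $C_+$ to $C_-$ otherwise.

Let $v$ be the vertex of $T$ fixed by $V$. Its stabilizer in $\widehat\HH_i$ normalizes $V$, and so preserves the minimal $V$-subtree $T'_V\subset T'$. By projection to $T'_V$, the stabilizer of each edge issuing from $v$ fixes a point of $T'_V$. Replace the vertices in the orbit of $v$ by copies of $T'_V$, attaching the edges equivariantly at such points. The result is an $\widehat\HH_i$-tree. Its minimal $B$-subtree is an $\FF$-tree whose vertex stabilizers lie in those of $T$, and in which $V$ is not elliptic.
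\end{proof}

\begin{lem}\label{grushko}
For all large $i$, the group $\HH_i$ fixes a Grushko tree $T_i$.
\end{lem}

\begin{proof}
Take a maximal $\HH_i$-invariant free factor system $\FF'\geq\FF$ other than $\{[B]\}$. Its members are individually invariant by Lemma \ref{periodic}(2). If $\FF'$ were nonsporadic, the finitely generated case of Theorem \ref{factor} would give an invariant proper $\FF'$-factor, and hence a larger system. So $\FF'$ is sporadic, and $\HH_i$ fixes an $\FF$-tree.

Choose such a tree $T_i$ with $\FF(T_i)$ minimal. Since $\HH_i$ also fixes $T_{i+1}$, Lemma \ref{refine} gives $\FF(T_i)\leq\FF(T_{i+1})$. The sequence of vertex systems therefore stabilizes. The stable system is $\HH$-invariant, and so is each of its members by Lemma \ref{periodic}(2). By our assumption on $\HH$, it equals $\FF$.
\end{proof}

We discard the initial terms, so that $T_i$ is a Grushko tree for all $i$.

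\subsection{Nielsen pairs}

Following \cite{BFH}, we call two distinct members of $\Omega$ a \emph{Nielsen pair} for $\HH$ if every element of $\HH$ has a representative that preserves both. We find such pairs by counting lifts. A \emph{lift} of $\HH_i$ is a homomorphism $\sigma:\HH_i\to\Aut(B)$ that selects a representative of each element. Let $\Sigma_i$ be the set of lifts whose image fixes at least two points of $\Omega$. The group $B$ acts on $\Sigma_i$ by conjugation, and the stabilizer of $\sigma$ is $\Fix(\sigma(\HH_i))$.

\begin{lem}\label{lifts}
Let $T$ be any Grushko tree fixed by $\HH_i$. Each edge $e$ of $T$ is fixed pointwise by a unique lift $\sigma_e$ of $\HH_i$. Edges that meet at a vertex with trivial stabilizer give the same lift. The lifts $\sigma_e$ are exactly the members of $\Sigma_i$.
\end{lem}

\begin{proof}
An automorphism of a finite connected graph that fixes all vertices of valence one and is unipotent on homology is the identity or a rotation of a circle \cite[Section 4.4 of the arXiv version]{BFH}. Each element of $\HH_i$ acts unipotently on $H_1(T/B)$, which is a quotient of $H_1(B)$. It fixes the vertices of $T/B$ with nontrivial group. There is at least one of these, and they include all vertices of valence one. So $\HH_i$ acts trivially on $T/B$. Since $B$ acts freely on the edges, the first two assertions follow.

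Every edge $e$ lies in a segment whose endpoints have nontrivial stabilizers and whose interior vertices do not. The lift $\sigma_e$ fixes this segment, so $\sigma_e\in\Sigma_i$. Conversely, a member of $\Sigma_i$ fixes two vertices of $T$, and hence an edge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
For $j\geq i$, apply Lemma \ref{lifts} to the actions of $\HH_i$ and $\HH_j$ on $T_j$. It shows that restriction is a $B$-equivariant surjection $\Sigma_j\to\Sigma_i$. The number of $B$-orbits in $\Sigma_i$ is therefore nondecreasing. It is at most the number of edges of $T_i/B$, so after discarding initial terms it is constant.

Choose representatives for the orbits in $\Sigma_1$ and extend them successively to $\Sigma_2,\Sigma_3,\dots$. At each stage they represent all the orbits, once each. Their stabilizers are eventually constant by Proposition \ref{chain}. So there is $i$ such that $\Sigma_j\to\Sigma_i$ is a bijection for all $j\geq i$.

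Suppose that $\sigma\in\Sigma_i$ fixes distinct $\omega,\omega'\in\Omega$. Then $\sigma$ fixes every edge of the corresponding segment of $T_j$. The lifts of $\HH_j$ given by these edges all restrict to $\sigma$, so they are equal. This common lift fixes $\omega$ and $\omega'$. As $j$ is arbitrary, $\omega$ and $\omega'$ form a Nielsen pair for $\HH$.

We now choose the pair. If $k\geq2$, take an embedded arc in $T_i/B$ that joins two vertices with nontrivial group and meets no others. If $k=1$, take an embedded circle, joined if necessary by a shortest arc to the vertex with nontrivial group, and form the closed path at that vertex that goes once around the circle. In both cases the path lifts to a segment of $T_i$ whose interior vertices have trivial stabilizers. By Lemma \ref{lifts} and the previous paragraph, the stabilizers $\omega,\omega'$ of its endpoints form a Nielsen pair for $\HH$.

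Since $\FF$ is nonsporadic, the path does not cover $T_i/B$. Collapsing its image shows that $\omega$ and $\omega'$ lie in an $\FF$-factor. The smallest $\FF$-factor containing both is proper, and is preserved by every representative of an element of $\HH$ that preserves $\omega$ and $\omega'$. So its conjugacy class is $\HH$-invariant. This is the desired contradiction.
\end{proof}

\section{A Kolchin Theorem for splittings}\label{splittings}

\subsection{Choosing the marking}

Let $\HH\leq\Out(A)$ be $USG$. Replace $\HH$ by a conjugate that preserves the largest possible number of subsets of $X$. By Lemma \ref{outzero}, $\HH\leq\Out^0(A)$, so we may use the notation of Section \ref{invariant}. This choice stays in force through Section \ref{induction}. We use it in the following form.

\begin{lem}\label{max}
Let $\Lambda\subset\Delta$ be a product pair of invariant sets, let $N=\Delta\setminus\Lambda$, and let $M\subset N$. Let $\theta\in\Aut(A_N)$ represent an element of $\Out^0(A_N)$ that preserves $\Xi\cap N$ for every invariant $\Xi\subset\Delta$. If the action of $\HH$ on $A_N$ preserves the conjugacy class of $\theta(A_M)$, then $\Lambda\cup M$ is invariant.
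\end{lem}

\begin{proof}
Elementary automorphisms of $A_N$ extend by the identity to elementary automorphisms of $A_\Lambda\times A_N$. So $\mathrm{id}\times\theta$ represents an element of $\Out^0(A_\Delta)$, and it preserves every invariant subset of $\Delta$. By Proposition \ref{extension} it is induced by some $\oa\in\PP$. The group $\oa^{-1}\HH\oa$ lies in $\PP$, so it preserves every member of $\GG$. It also preserves $\Lambda\cup M$. By maximality, $\Lambda\cup M\in\GG$.
\end{proof}

\subsection{Consecutive invariant sets}

Invariant sets $\Theta\subsetneq\Delta$ are \emph{consecutive} if no invariant set lies strictly between them.

\begin{prop}\label{step}
Let $\Theta\subsetneq\Delta$ be consecutive and let $D=\Delta\setminus\Theta$. All vertices of $D$ have the same set $\Lambda$ of neighbors in $\Theta$, and $\Lambda$ is invariant. If $|D|\geq2$, then $\Lambda\neq\Theta$ and $\Lambda\cup D$ is invariant.
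\end{prop}

\begin{proof}
Let $\Lambda$ be maximal among the sets $\lk(v)\cap\Theta$ with $v\in D$, and let $D'$ be the set of $v\in D$ that realize it. We check that $\Theta\cup D'$ is invariant. If $v\in D'$ and $v\preceq x\in D$, then $\Lambda\subset\lk(x)$, so $x\in D'$. This gives (I1). If $x\in D\setminus D'$, choose $z\in\Lambda\setminus\st(x)$. The vertices of $\Theta\setminus\st(x)$ are $\sim_x$-equivalent to $z$, and the vertices of $D'$ are adjacent to $z$. This gives (I2). Hence $D'=D$.

Next, $\Lambda$ is invariant. Fix $v\in D$. If $u\in\Lambda$ and $u\preceq x$, then $x\in\Theta$ and $v\in\lk(u)\subset\st(x)$, so $x\in\Lambda$. If $x\in\Theta\setminus\Lambda$, then $v$ lies outside $\st(x)$ and is adjacent to all of $\Lambda$, which gives (I2).

We record two facts about an invariant set $\Xi\subset\Delta$ that meets $D$.
\begin{enumerate}
\item[(a)] $\Xi\cup\Lambda$ is invariant.
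\item[(b)] If $\Xi$ also meets $\Theta\setminus\Lambda$, then $D\subset\Xi$.
\end{enumerate}
Unions of invariant sets always satisfy (I1). For (a), let $x\in\Delta\setminus(\Xi\cup\Lambda)$. If $x\in D$, then $\Lambda\subset\st(x)$. Otherwise a vertex of $\Xi\cap D$ lies outside $\st(x)$ and is adjacent to all of $\Lambda$. In both cases (I2) holds. For (b), a vertex of $\Xi\cap(\Theta\setminus\Lambda)$ lies outside $\st(x)$ for every $x\in D$. So $\Xi\cup\Theta$ satisfies (I2), and must equal $\Delta$.

Assume from now on that $|D|\geq2$. There are two cases to rule out.

\medskip\noindent{\bf Case 1:} $\Lambda=\Theta$. Then $\Theta\subset\Delta$ is a product pair. By (a), every invariant subset of $\Delta$ that meets $D$ contains $D$. In particular $u\leq v$ for all $u,v\in D$, by Lemma \ref{closure}(1). If some $u\in D$ has a neighbor in $D$, it follows that $u$ is adjacent to all other vertices of $D$, and then that $D$ is a clique. So $A_D$ is free abelian or free, of rank at least two.

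In the first case $\HH$ fixes a primitive vector, by Kolchin's theorem. In the second it preserves the conjugacy class of a nontrivial proper free factor, by Theorem \ref{factor} with $\FF=\emptyset$. So $\HH$ preserves the class of $\theta(A_M)$ for some $\theta\in\Aut(A_D)$ and some $\emptyset\neq M\subsetneq D$. Here $\Out^0(A_D)=\Out(A_D)$, so $\Theta\cup M$ is invariant by Lemma \ref{max}. This is impossible, since $\Theta$ and $\Delta$ are consecutive.

\medskip\noindent{\bf Case 2:} $\Lambda\cup D$ is not invariant. Put $\Delta'=\cl(\Lambda\cup D)$ and $\Theta'=\Theta\cap\Delta'$. Then $\Lambda\subsetneq\Theta'$, and by (b) the sets $\Theta'\subset\Delta'$ are consecutive. They give the same $D$ and $\Lambda$. So we may assume that $\Delta=\cl(\Lambda\cup D)$.

Let $N$ be the set of vertices of $\Delta\setminus\Lambda$ that are adjacent to all of $\Lambda$. The set $\Lambda\cup N$ is invariant. Indeed, if $u\in N$ and $u\preceq x$, then $\Lambda\subset\st(x)$, which gives (I1). If $x\in\Delta\setminus(\Lambda\cup N)$, there is $z\in\Lambda\setminus\st(x)$, and $z$ is adjacent to all of $N$, which gives (I2). Since $D\subset N$, we conclude that $\Delta=\Lambda\cup N$. So $\Lambda\subset\Delta$ is a product pair. By (a) and (b), every invariant $\Xi\subset\Delta$ satisfies
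\begin{equation}\label{three}
\Xi\subset\Theta,\qquad\text{or}\qquad\Xi\subset\Lambda\cup D,\qquad\text{or}\qquad N\subset\Xi.
\end{equation}

Put $E_0=\Theta\setminus\Lambda$ and fix $x_0\in E_0$. No edge joins $E_0$ to $D$. The relation $\sim_{x_0}$ cuts $D$ into parts, with no edges between different parts. Let $E_1,\dots,E_k$ be those parts $E$ for which $x_0\notin\cl(E)$. By Lemma \ref{closure}(3) the other parts are single vertices; call their union $R$. Then
$$B:=A_N=A_{E_0}*A_{E_1}*\cdots*A_{E_k}*F(R),$$
where $F(R)$ is free on $R$. For $j\geq1$, \eqref{three} and (I2) give $\cl(E_j)\subset\Lambda\cup E_j$, so $\Lambda\cup E_j$ is invariant by (a). So is $\Lambda\cup E_0=\Theta$. Hence the action of $\HH$ on $B$ preserves each member of $\FF=\{[A_{E_0}],\dots,[A_{E_k}]\}$.

An invariant subset of $\Lambda\cup D$ omits $x_0$, so it misses $R$ and meets at most one $E_j$. Thus \eqref{three} improves to
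\begin{equation}\label{two}
\Xi\cap N\subset E_j\ \text{ for some }j\geq0,\qquad\text{or}\qquad N\subset\Xi.
\end{equation}
If $\FF$ were sporadic, then $D$ would be $E_1$ or a single vertex. Both are excluded. By Theorem \ref{factor}, $\HH$ preserves the conjugacy class of a proper $\FF$-factor $V$.

Write $B=V*V'$, with each $A_{E_j}$ conjugate into $V$ or $V'$. By Kurosh's theorem, each of $V,V'$ is a free product of conjugates of some of the $A_{E_j}$ and a free group. Each $j$ occurs exactly once, and the two free ranks add up to $|R|$. So $V=\theta(A_M)$ for some $M\subset N$ and some $\theta\in\Aut(B)$ that acts on each $A_{E_j}$ by a conjugation.

By \eqref{two}, $\theta$ preserves $\Xi\cap N$ for every invariant $\Xi\subset\Delta$. We apply Lemma \ref{outzero} to $B$. If $u$ is isolated in $N$, then $L_u$ is all of $H_1(B;\mathbb Q)$. Otherwise $L_u$ is spanned by vertices that are not isolated in $N$; these lie outside $R$, so $\theta$ fixes their homology classes. Hence $\theta$ represents an element of $\Out^0(B)$.

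By Lemma \ref{max}, $\Lambda\cup M$ is invariant. Now \eqref{two} says that $M=N$ or that $M\subset E_j$ for some $j$. Both contradict the fact that $V$ is a proper $\FF$-factor.
\end{proof}

\subsection{Invariant splittings}

\begin{prop}\label{reps}
In the situation of Proposition \ref{step}, let $\oa\in\PP$.
\begin{enumerate}
\item If $D=\{w\}$, then $\oa|\Delta$ has a representative $\phi$ with $\phi(A_\Theta)=A_\Theta$ and $\phi(w)\in A_\Theta w^{\pm1}A_\Theta$. The exponent is $+1$ if $\oa$ is unipotent.
\item If $|D|\geq2$, then $\oa|\Delta$ has a representative that preserves $A_\Theta$ and $A_{\Lambda\cup D}$, and hence their intersection $A_\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case the automorphisms described form a group, so we may assume that $\oa$ is elementary. Inversions have the required form, and so do transvections by (I1). A partial conjugation by $x\notin\Delta$ induces the identity. Otherwise it induces a partial conjugation $\pi_{x,C}$ of $A_\Delta$. This has the same outer class as $\pi_{x,C'}^{-1}$, where $C'$ is the complement of $C$ in $\Delta\setminus\st(x)$.

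In case (1), if $x\in\Theta$ then $\pi_{x,C}$ has the required form. If $x=w$, then $C$ or $C'$ is empty by (I2) for $\Theta$. The exponent of $w$ is an eigenvalue of $\oa|\Delta$ on homology.

In case (2), $\pi_{x,C}$ and $\pi_{x,C'}$ preserve every special subgroup containing $x$. If $x$ lies in only one of $\Theta$ and $\Lambda\cup D$, then by (I2) the other set misses $C$ or misses $C'$. The corresponding representative fixes that set pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Take $\Delta=X$, and let $\Theta$ be a maximal proper invariant subset. If $D=\{w\}$, then $A$ is an HNN extension of $A_\Theta$ over $A_\Lambda$ with stable letter $w$. Otherwise $A=A_\Theta*_{A_\Lambda}A_{\Lambda\cup D}$, and both factors are proper. The representatives in Proposition \ref{reps} permute the cosets of the vertex groups and preserve adjacency in the Bass--Serre tree.
\end{proof}

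\begin{lem}\label{U}
The unipotent elements of $\PP$ form a finitely generated subgroup $\UU$ that contains $\HH$.
\end{lem}

\begin{proof}
Suppose that $u\preceq v\preceq u$ and $u\neq v$. Let $\Delta=\cl(u)=\cl(v)$, and let $\Theta$ be a maximal proper invariant subset of $\Delta$. Then $u,v\in D$. By Proposition \ref{step}, $\Lambda\cup D$ is a proper invariant subset of $\Delta$ containing $u$, which is absurd. So $\preceq$ is a partial order.

Extend it to a total order of $X$. The elementary generators of $\PP$, and hence all its elements, act on homology by triangular matrices with diagonal entries $\pm1$. Thus $\UU$ is the kernel of a homomorphism $\PP\to\{\pm1\}^n$. The group $\PP$ is finitely generated by Theorem \ref{generators}(2), so $\UU$ is too.
\end{proof}

\section{Proof of the main theorem}\label{mainproof}

We will show that $\UU$ is triangular.

\subsection{Blow-ups}

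The Salvetti complex $S_\Gamma\subset(S^1)^X$ is the union of the coordinate tori $\mathbb T^\sigma$ over all cliques $\sigma$ of $\Gamma$, including the empty one. It is a nonpositively curved cube complex with one vertex and with fundamental group $A$. The next construction is in the spirit of the blow-ups of \cite{CSV}, but it allows separating hyperplanes.

\begin{defn}
Let $K$ be a finite $CAT(0)$ cube complex. Let $K_x$, for $x\in X$, be nonempty convex subcomplexes with $K_x\cap K_y\neq\emptyset$ whenever $x$ and $y$ are adjacent. Put $K_\sigma=\bigcap_{x\in\sigma}K_x$, with $K_\emptyset=K$. The associated \emph{blow-up} is
$$Y=\bigcup_\sigma K_\sigma\times\mathbb T^\sigma\ \subset\ K\times S_\Gamma.$$
\end{defn}

The $1$-skeleton of $Y$ consists of that of $K$, whose edges we label $1$, and a loop labelled $x$ at each vertex of $K_x$. An edge path \emph{reads} the product of its labels, an element of $A$. There is one hyperplane of $Y$ for each hyperplane of $K$, and one for each $x\in X$.

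\begin{lem}
A blow-up is nonpositively curved, and reading labels is an isomorphism $\pi_1(Y,p)\to A$ for each vertex $p$.
\end{lem}

\begin{proof}
Links are simplicial because $Y\subset K\times S_\Gamma$. Consider half-edges at $p$ that pairwise span squares of $Y$. Those in $K$ span a cube $Q$ of $K$, and the labels of the others form a clique $\sigma$. For each $x\in\sigma$, the vertex $p$ and the edges of $Q$ at $p$ lie in $K_x$. So $Q\subset K_\sigma$ by convexity, and $Q\times\mathbb T^\sigma\subset Y$. Thus links are flag complexes.

The subcomplex $K$ is simply connected and contains all vertices. The squares of $K_x\times S^1$ identify all loops labelled $x$. The remaining squares outside $K$ impose exactly the commutation relations of $A$.
\end{proof}

Given a filtration of $Y$, let $A(p,i)\leq A$ be the group of elements read by loops at $p$ in $Y_{i-1}$. Call $\phi\in\Aut(A)$ \emph{adapted} to $Y$ if there are elements $c_p\in A$, one for each vertex, such that
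\begin{equation}\label{adapted}
c_p\,\phi(g)\,c_q^{-1}\in A(p,i)\,g\,A(q,i)
\end{equation}
for every edge from $p$ to $q$ with label $g$ and height $i$. This depends only on the outer class, since for $\iota_a\phi$ we can use the elements $c_pa^{-1}$.

\begin{lem}\label{realize}
If $\phi$ is adapted to $Y$, then its outer class has an upper triangular representative on $Y$.
\end{lem}

\begin{proof}
Send each edge $e$ as in \eqref{adapted} to a path $v_eeu_e$ that reads $c_p\phi(g)c_q^{-1}$, with $v_e$ and $u_e$ loops in $Y_{i-1}$. A loop at $p$ that reads $a$ is then sent to a loop that reads $c_p\phi(a)c_p^{-1}$. So the map extends over the squares, and then over $Y$ because $Y$ is aspherical. The extension induces $\iota_{c_p}\phi$ on $\pi_1(Y,p)$, and is therefore a homotopy equivalence.
\end{proof}

\subsection{The induction}\label{induction}

\begin{prop}\label{build}
Let $\Lambda_0\subset\Delta$ be a product pair of invariant sets with $d=|\Delta\setminus\Lambda_0|\geq1$. There is a filtered blow-up for $A_{\Delta\setminus\Lambda_0}$ to which all automorphisms induced by $\UU$ are adapted. It has one hyperplane if $d=1$, and at most $\frac{3d}2-1$ otherwise.
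\end{prop}

\begin{proof}
We induct on $d$. If $d=1$, then $\UU$ acts trivially and we take a circle.

Let $d\geq2$. Choose an invariant set $\Theta$ of largest cardinality with $\Lambda_0\subset\Theta\subsetneq\Delta$. Let $D$ and $\Lambda$ be as in Proposition \ref{step}; note that $\Lambda_0\subset\Lambda$. Write $\bar\Theta=\Theta\setminus\Lambda_0$ and $\bar\Lambda=\Lambda\setminus\Lambda_0$. Induction applied to $\Lambda_0\subset\Theta$ gives a filtered blow-up $Y'$ for $A_{\bar\Theta}$, with data $K'$ and $K'_x$. (The set $\bar\Theta$ is nonempty, since otherwise $|D|\geq 2$ and $\Lambda=\Theta$.) Let $Q=K'$ if $\bar\Lambda\neq\emptyset$, and let $Q$ be a vertex of $K'$ if $\bar\Lambda=\emptyset$.

Given an element of $\UU$, take the representative provided by Proposition \ref{reps}. It preserves the normal subgroup $A_{\Lambda_0}$ of $A_\Delta$. Let $\phi$ be the induced automorphism of $A_{\Delta\setminus\Lambda_0}$. Let $c'_p\in A_{\bar\Theta}$ be elements satisfying \eqref{adapted} on $Y'$ for the restriction of $\phi$ to $A_{\bar\Theta}$. The complexes constructed below do not depend on $\phi$.

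\medskip\noindent{\bf Case 1:} $D=\{w\}$. Keep $K'$ and the $K'_x$, put $K_w=Q$, and place the new hyperplane last. Take $c_p=c'_p$. Condition \eqref{adapted} still holds on the old edges. On a new edge at $p$ it asks that $c'_p\phi(w)(c'_p)^{-1}\in A_{\bar\Theta}wA_{\bar\Theta}$, which follows from Proposition \ref{reps}(1). The number of hyperplanes is $2$ if $d=2$. Otherwise it is at most $\frac{3(d-1)}2\leq\frac{3d}2-1$.

\medskip\noindent{\bf Case 2:} $|D|\geq2$. Then $\Lambda\cup D$ is a proper invariant subset of $\Delta$ that contains $\Lambda_0$. The choice of $\Theta$ gives $|\bar\Theta|\geq|D|\geq2$.

Induction applied to the product pair $\Lambda\subset\Lambda\cup D$ gives a filtered blow-up $Y''$ for $A_D$, with data $K''$ and $K''_x$. The automorphism $\phi$ preserves $A_{\bar\Lambda}$ and $A_{\bar\Lambda}\times A_D$. So there is $\beta\in\Aut(A_D)$ with $\phi(g)\in A_{\bar\Lambda}\beta(g)$ for all $g\in A_D$. Let $c''_q\in A_D$ be elements satisfying \eqref{adapted} on $Y''$ for $\beta$.

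Form $K^+$ from $K''$ by attaching one edge that joins a vertex $q_0$ to a new vertex $o$. Define
$$K=(K'\times\{o\})\cup(Q\times K^+),\qquad
K_x=\begin{cases}
K'_x\times\{o\}&\text{if }x\in\bar\Theta\setminus\bar\Lambda,\\
K'_x\times K^+&\text{if }x\in\bar\Lambda,\\
Q\times K''_x&\text{if }x\in D.
\end{cases}$$
The complex $K$ is a product or a wedge of $CAT(0)$ cube complexes. The $K_x$ are convex, and those of adjacent vertices meet. Let $Y$ be the associated blow-up. Order its hyperplanes by listing first those of $Y'$, then those of $Y''$, and last the one dual to the new edge. Their number is at most
$$\Big(\frac{3|\bar\Theta|}2-1\Big)+\Big(\frac{3|D|}2-1\Big)+1=\frac{3d}2-1.$$

Let $r:A_{\bar\Theta}\to A_{\bar\Lambda}$ be the retraction. Put
$$c_{(p,o)}=c'_p\quad(p\in K'),\qquad c_{(p,q)}=r(c'_p)\,c''_q\quad(p\in Q,\ q\in K'').$$
There are four kinds of edges on which to check \eqref{adapted}. In each case $g$ is the label and $i$ the height.

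\emph{Edges of $Y'\times\{o\}$.} The condition is inherited from $Y'$.

\emph{Edges from $(p,q)$ to $(p',q)$, with $q\in K''$ and $g\in\bar\Lambda\cup\{1\}$.} These occur only if $\bar\Lambda\neq\emptyset$, and are copies of edges of $Y'$. Since $c''_q$ commutes with $A_{\bar\Lambda}$ and $\phi(g)\in A_{\bar\Lambda}$,
$$c_{(p,q)}\,\phi(g)\,c_{(p',q)}^{-1}=r\big(c'_p\,\phi(g)\,(c'_{p'})^{-1}\big).$$
Take the two loops in $Y'_{i-1}$ that verify \eqref{adapted} for the original edge, and delete from them all edges with labels in $\bar\Theta\setminus\bar\Lambda$. The deleted edges are loops, so what remains is a pair of loops. Their copies over $q$ verify \eqref{adapted} in $Y$.

\emph{Edges from $(p,q)$ to $(p,q')$ in $\{p\}\times Y''$, with $p\in Q$.} Here $g\in D\cup\{1\}$, and
$$c_{(p,q)}\,\phi(g)\,c_{(p,q')}^{-1}\in A_{\bar\Lambda}\cdot c''_q\,\beta(g)\,(c''_{q'})^{-1}.$$
All edges of the second kind have height less than $i$, so $A_{\bar\Lambda}\leq A((p,q),i)$. The condition now follows from the one for $Y''$.

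\emph{Edges from $(p,o)$ to $(p,q_0)$.} These have label $1$ and greatest height. The groups $A((p,o),i)$ and $A((p,q_0),i)$ are $A_{\bar\Theta}$ and $A_{\bar\Lambda\cup D}$. They contain $c_{(p,o)}$ and $c_{(p,q_0)}$ respectively, so \eqref{adapted} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (2) implies (1).

Assume (1). Conjugating $\HH$ only changes the marking, so we may make the choice of Section \ref{splittings}. Proposition \ref{build} for the pair $\emptyset\subset X$, with Lemma \ref{realize}, shows that $\UU$ is triangular with the stated bound. Hence so is $\HH\leq\UU$. If $\Gamma$ has no edges, then $\bar\Lambda$ is empty at every step, so $K$ is a tree, each $K_x$ is a vertex, and $Y$ is a graph. If $\Gamma$ is complete, then $\Lambda=\Theta$ at every step, so only Case 1 occurs, $K$ is a point, and $Y$ is the torus.

Assume (3), and let $f$ be upper triangular. Its action on cellular $1$-chains is unipotent, so its action on $H_1$ is too. For an edge $e$ we have $f^{k+1}(e)=f^k(v_e)f^k(e)f^k(u_e)$. By induction on the height $i$ of $e$, the path $f^k(e)$ has length $O(k^{i-1})$. This gives (2).
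\end{proof}

\begin{proof}[Proof of Corollary \ref{maximal}]
The union of a chain of $UPG$ groups is $UPG$, so every $UPG$ group lies in a maximal one. Let $\HH$ be maximal, and conjugate it as in Section \ref{splittings}. The group $\UU$ is triangular, hence $UPG$, and so $\HH=\UU$. This group is finitely generated by Lemma \ref{U}. It is determined by $\GG$, and there are only finitely many collections of subsets of $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
The eigenvalues on homology of a subexponential element have modulus at most $1$. Their product is $\pm1$, so they lie on the unit circle. An integer matrix with this property that is trivial modulo $3$ is unipotent \cite[Proposition 3.5]{BFH}. So $\HH_3$ is $USG$, and is triangular by Theorem \ref{main}.

For the estimate we may conjugate and assume that $S\subset\UU$. We claim that, for each nonempty invariant $\Delta$, the classes $s|\Delta$ with $s\in S$ have representatives whose $k$-fold products send the generators to words of length $O(k^{|\Delta|-1})$. The case $\Delta=X$ gives the corollary. If the claim holds for $\Delta$, then any other choice of representatives gives $O(k^{|\Delta|})$, because
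$$\iota_{a_1}\phi_1\cdots\iota_{a_k}\phi_k=\iota_a\,\phi_1\cdots\phi_k,\qquad a=a_1\,\phi_1(a_2)\cdots(\phi_1\cdots\phi_{k-1})(a_k).$$

The claim is clear if $|\Delta|=1$. Otherwise choose $\Theta$ so that $\Theta\subset\Delta$ are consecutive, and take the representatives of Proposition \ref{reps}. If $|D|\geq2$, apply the last observation and induction to the proper subsets $\Theta$ and $\Lambda\cup D$. If $D=\{w\}$, compose the representatives with conjugations by elements of $A_\Theta$ so that they restrict to those given by induction for $\Theta$. A $k$-fold product then sends $w$ to a product of $w$ and $2k$ words of length $O(k^{|\Delta|-2})$. This proves the claim.
\end{proof}

\subsection{A group that does not lift}

\begin{ex}\label{bull}
Let $\Gamma$ be a triangle with vertices $z,c,b$, together with a vertex $w$ adjacent only to $z$ and a vertex $y$ adjacent only to $c$. The group $A$ has trivial center. Consider the elementary automorphisms
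$$\alpha:w\mapsto bwb^{-1},\qquad\tau:b\mapsto bc,\qquad\tau':b\mapsto bz.$$
Their outer classes generate a group $\HH$ that is triangular on $S_\Gamma$ for the order $z,c,b,w,y$. The automorphism $\tau'$ commutes with $\alpha$ and $\tau$, and $\tau\alpha=\iota_c\alpha\tau$. So $\HH$ is an abelian $UPG$ group.

A lift of $\HH$ to $\Aut(A)$ would provide commuting automorphisms $\iota_a\alpha$, $\iota_t\tau$ and $\iota_{t'}\tau'$. Commutation of the first with the other two says that
$$t\,\tau(a)\,c=a\,\alpha(t),\qquad t'\,\tau'(a)=a\,\alpha(t').$$
The automorphism $\alpha$ acts trivially on homology. So the first equation forces the exponent sum of $b$ in $a$ to be $-1$, and the second forces it to be $0$. Hence there is no lift. In particular, on no marked cube complex can representatives of the elements of $\HH$ be chosen to form a copy of $\HH$ up to homotopy relative to the vertices.
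\end{ex}

\begin{thebibliography}{BFH}

\bibitem[BFH]{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $\Out(F_n)$ II: A Kolchin type theorem}, Ann. of Math. \textbf{161} (2005), 1--59; arXiv:math/9712218.

\bibitem[CSV]{CSV} R. Charney, N. Stambaugh and K. Vogtmann, \emph{Outer space for untwisted automorphisms of right-angled Artin groups}, Geom. Topol. \textbf{21} (2017), 1131--1178.

\bibitem[CV]{CV} R. Charney and K. Vogtmann, \emph{Finiteness properties of automorphism groups of right-angled Artin groups}, Bull. Lond. Math. Soc. \textbf{41} (2009), 94--102.

\bibitem[DJ]{DJ} M. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra \textbf{153} (2000), 229--235.

\bibitem[DW]{DW} M. Day and R. Wade, \emph{Relative automorphism groups of right-angled Artin groups}, J. Topol. \textbf{12} (2019), 759--798.

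\bibitem[Fi]{Fi} E. Fioravanti, \emph{Growth of automorphisms of virtually special groups}, arXiv:2501.12321.

\bibitem[FM]{FM} S. Francaviglia and A. Martino, \emph{Stretching factors, metrics and train tracks for free products}, Illinois J. Math. \textbf{59} (2015), 859--899.

\bibitem[GH]{GH} V. Guirardel and C. Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, Geom. Topol. \textbf{26} (2022), 71--126; arXiv:1901.05046.

\bibitem[GL]{GL} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. Lond. Math. Soc. \textbf{94} (2007), 695--714.

\bibitem[HM]{HM} M. Handel and L. Mosher, \emph{Subgroup decomposition in $\Out(F_n)$}, Mem. Amer. Math. Soc. \textbf{264} (2020), Part II; arXiv:1302.2379.

\bibitem[Ko]{Ko} E. Kolchin, \emph{On certain concepts in the theory of algebraic matric groups}, Ann. of Math. \textbf{49} (1948), 774--789.

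\bibitem[La]{La} M. Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. \textbf{52} (1995), 318--334.

\bibitem[Se]{Se} H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra \textbf{126} (1989), 34--60.

\bibitem[To]{To} E. Toinet, \emph{Conjugacy $p$-separability of right-angled Artin groups and applications}, Groups Geom. Dyn. \textbf{7} (2013), 751--790.

\end{thebibliography}

\end{document}
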